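\documentclass[10pt,reqno]{amsart}
\usepackage{fullpage,amsthm,amsmath,amsfonts,amssymb}

\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\s}{\mathbb S}
\newcommand{\h}{\mathcal H}
\newcommand{\E}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\p}{\partial}
\newcommand{\e}{\epsilon}
\newcommand{\al}{\alpha}
\newcommand{\lam}{\lambda}
\newcommand{\vphi}{\varphi}
\newcommand{\lx}{\lessapprox}

\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{ppn}[lem]{Proposition}
\newtheorem{defn}[lem]{Definition}

\title{Soliton Resolution for Equivariant Wave Maps\\ on Wormholes in All Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove soliton resolution for finite energy equivariant wave maps on the wormhole
$\R\times(\R\times\s^{d-1})$, $ds^2=-dt^2+dr^2+a(r)^2d\Omega^2$, in every dimension $d\ge2$ and every equivariance class. For $d\ge3$ the wormhole may be any asymptotically conic one and the target any real analytic rotationally symmetric manifold, and every solution is asymptotic to a single harmonic map plus a linear wave. This was known for $d=3$, $a=\sqrt{r^2+1}$ and target $\s^3$ by work of Rodriguez. For $d=2$, Euclidean ends and target $\s^2$, which includes the model of Bizo\'n, Jendrej and Maliborski, every solution decomposes, continuously in time, into finitely many separating kinks and antikinks and a linear wave. Both results follow from a rigidity theorem for nonradiative solutions, proved by evolving the equation in the radial variable.
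\end{abstract}

\maketitle

\section{Introduction}

Wave maps are the Lorentzian counterparts of harmonic maps. A map $U$ from a spacetime $(M,\mathbf g)$ to a Riemannian manifold is a wave map if it is formally stationary for $\frac12\int_M \mathbf g^{\mu\nu}\langle\p_\mu U,\p_\nu U\rangle$. This paper concerns their long time behavior when $M=\R\times(\R\times\s^{d-1})$, $d\ge2$, carries a \emph{wormhole} metric
\[
ds^2=-dt^2+dr^2+a(r)^2d\Omega^2,\qquad t,r\in\R .
\]
We always assume that $a$ is smooth and positive and that both ends are asymptotically conic: for some $a_\pm>0$,
\begin{equation}\label{conic}
a'(r)\to\pm a_\pm,\qquad ra''(r)\to0\qquad\text{as }r\to\pm\infty .
\end{equation}
The standard wormhole is $a=\sqrt{r^2+1}$. In general $a$ need not be even and may have any number of throats.

Let the target have the metric $d\psi^2+g(\psi)^2d\Omega^2$ with $g$ smooth; the round sphere is $g=\sin$. An $\ell$--equivariant map has the form $U=(\psi(t,r),\Theta(\omega))$, where $\Theta$ is a map between spheres whose components are spherical harmonics of degree $\ell\ge1$. It is a wave map when
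\begin{equation}\label{eq}
\psi_{tt}-\psi_{rr}-(d-1)\frac{a'}{a}\psi_r+\frac{f(\psi)}{a^2}=0,\qquad f=\kappa gg',\quad \kappa=\ell(\ell+d-2).
\end{equation}
We write $\vec\psi=(\psi,\psi_t)$ and, for $J\subset\R$,
\[
\E(\vec\psi;J)=\frac12\int_J\Big(\psi_t^2+\psi_r^2+\kappa\frac{g(\psi)^2}{a^2}\Big)a^{d-1}dr,\qquad
\|\vec\vphi\|_{\h(J)}^2=\int_J\Big(\vphi_t^2+\vphi_r^2+\frac{\vphi^2}{a^2}\Big)a^{d-1}dr,
\]
omitting $J$ when $J=\R$. In the cases treated below, finite energy data launch a unique global solution. The energy $\E$ and the \emph{end values} $\psi_\pm=\psi(t,\pm\infty)$, which are zeros of $g$, are conserved. Static solutions of finite energy are called \emph{harmonic maps}.

The soliton resolution conjecture predicts that every solution eventually splits into harmonic maps and a solution of the linear equation
\begin{equation}\label{lin}
\vphi_{tt}-\vphi_{rr}-(d-1)\frac{a'}{a}\vphi_r+\frac{\kappa}{a^2}\vphi=0 .
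\end{equation}
For $d=3$, $a=\sqrt{r^2+1}$ and $g=\sin$, the conjecture was formulated by Bizo\'n and Kahl \cite{BK}. It was proved by Rodriguez, in \cite{R1} for $\ell=1$ and in \cite{R2} for all $\ell$. Our first theorem removes the restrictions on the dimension, the wormhole and the target.

\begin{thm}\label{t1}
Let $d\ge3$ and assume \eqref{conic}. For every finite energy solution $\psi$ of \eqref{eq} there are a finite energy solution $\vphi_L$ of \eqref{lin} and harmonic maps $Q_t$, all with the same energy and with the end values of $\psi$, such that
\[
\vec\psi(t)=(Q_t,0)+\vec\vphi_L(t)+o_\h(1)\qquad\text{as }t\to\infty .
\]
If $g$ is real analytic, then $Q_t=Q$ can be taken independent of $t$. If $g=\sin$ and $a$ is convex, then $Q$ is the unique harmonic map with end values $\psi_\pm$.
\end{thm}

No stability, nondegeneracy or uniqueness of harmonic maps is assumed.

Dimension two behaves differently, because the ends are energy critical. Here we take $g=\sin$, write $k=\ell$, and assume in addition to \eqref{conic} that the ends are Euclidean:
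\begin{equation}\label{euc}
a(r)=|r|+\nu_\pm+O(|r|^{-1})\qquad\text{as }r\to\pm\infty
\end{equation}
for some constants $\nu_\pm$. In the variable $x=\int dr/a$, equation \eqref{eq} reads
\begin{equation}\label{eqx}
a^2\psi_{tt}=\psi_{xx}-f(\psi),\qquad f(\psi)=k^2\sin\psi\cos\psi ,
\end{equation}
and there is a whole line of harmonic maps, the translates of the kink $Q(x)=2\arctan e^{-kx}$, of energy $2k$.

\begin{thm}\label{t2}
Let $d=2$, $g=\sin$, $k\ge1$, and assume \eqref{conic} and \eqref{euc}. For every finite energy solution $\psi$ of \eqref{eq} there are a finite energy solution $\vphi_L$ of \eqref{lin}, an integer $N\ge0$, signs $\iota_j\in\{\pm1\}$ and $C^1$ functions $c_1(t)<\dots<c_N(t)$ such that, as $t\to\infty$,
\[
\vec\psi(t)=\Big(\psi_++\sum_{j=1}^N\iota_jQ(x-c_j(t)),\,0\Big)+\vec\vphi_L(t)+o_\h(1),
\qquad c_{j+1}(t)-c_j(t)\to\infty,\qquad \frac{e^{|c_j(t)|}}{t}\to0 .
\]
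\end{thm}

By time reversal, both theorems also hold as $t\to-\infty$.

The two dimensional model on the standard wormhole was introduced by Bizo\'n, Jendrej and Maliborski \cite{BJM}. They describe the expected end states, give formal and numerical evidence for expanding chains of kinks and antikinks, and leave open the asymptotic orbital stability of a single kink. Theorem \ref{t2} establishes these end states for all data. In particular, if $|\psi_+-\psi_-|=\pi$ and $\E<6k$, then $N$ is odd and $2kN\le\E$, so the solution is asymptotic to one modulated kink plus radiation. We do not determine which configurations occur, nor whether a kink that stays near the throat comes to rest.

The proofs in \cite{R1,R2} follow the work of Kenig, Lawrie, Liu and Schlag on exterior wave maps \cite{KLS,KLLS}. They combine concentration--compactness with channels of energy \cite{DKM} in the odd dimension $2\ell+3$. On a Euclidean end of dimension $d$ the relevant dimension is $2\ell+d$, which may be even, and on a conic end it need not be an integer. On $\R^{1+2}$, soliton resolution was obtained along a sequence of times by C\^ote \cite{C} and Jia and Kenig \cite{JK}, and for all times by Duyckaerts, Kenig, Martel and Merle \cite{DKMM} for $k=1$ and by Jendrej and Lawrie \cite{JL} for all $k$. The argument of \cite{JL} rests on a virial identity, which loses its sign at a throat.

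Our proof has three steps. First, integration along characteristics shows that every limit of $\psi$ at late times, rescaled if $d=2$, is \emph{nonradiative}. Second, we prove that nonradiative solutions are static. Third, multiplier identities show that no energy is left between the solitons and the radiation. Compactness arguments that avoid a minimal counterexample appear in \cite{DY,Je}, and characteristics were used to study nonradiative solutions in \cite{S}.

The second step is the main one. Each time derivative of a nonradiative solution gains a factor $r^{-1}$. When the equation is solved in the $r$ direction, however, a nonzero solution can decay only at a fixed polynomial rate. For $d\ge3$ this forces a high time derivative to vanish. For $d=2$ it shows that the far field is, to leading order, $ct^mr^{-k}$ with $m$ an \emph{integer}, in line with the classification of nonradiative waves by Collot, Duyckaerts, Kenig and Merle \cite{CDKM}. If $m\ge1$, we continue the solution inward and find a chain of alternating kinks of the type computed formally in \cite{BJM}. The exponents of such a chain, a parity condition and a second order correction together are incompatible with $m$ being an integer.

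Section 2 treats harmonic maps and Section 3 extracts the radiation. Section 4 contains the compactness argument and Section 5 the rigidity theorem. Theorems \ref{t1} and \ref{t2} are proved in Section 6.

\section{Harmonic Maps}

We first record some consequences of finite energy. If $d\ge3$, the Cauchy--Schwarz and Hardy inequalities give, for $R\ge0$ and $\phi(\infty)=0$,
\begin{equation}\label{hardy}
a(R)^{d-2}\phi(R)^2+\int_R^\infty\phi^2a^{d-3}dr\le C\int_R^\infty\phi_r^2a^{d-1}dr .
\end{equation}
If $d=2$, we have the Bogomolny inequality
\begin{equation}\label{bog}
\Big|\int_{\psi(r_1)}^{\psi(r_2)}k|\sin y|\,dy\Big|\le\E(\vec\psi;[r_1,r_2]).
\end{equation}
In both cases the end values exist and are zeros of $g$, and
\begin{equation}\label{strauss}
|\psi-\psi_\pm|\lesssim a^{1-d/2}\qquad\text{for }\pm r\ge0,
\end{equation}
with a constant depending on the energy. For $d=2$ a harmonic map satisfies $\psi_x^2=k^2\sin^2\psi$. It is therefore a constant in $\pi\Z$ or one of the kinks $j\pi\pm Q(x-c)$.

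\begin{ppn}\label{harm}
Let $d\ge3$, and let $\cS$ be the set of harmonic maps with given end values and energy at most $E_0$, with the distance of $\h$. Then $\cS$ is compact, and the energy is constant on its connected subsets. If $g$ is real analytic, these subsets are points. If $g=\sin$ and $a$ is convex, $\cS$ has at most one element.
\end{ppn}

\begin{proof}
The difference $\phi$ of two elements of $\cS$ solves $(a^{d-1}\phi')'=a^{d-3}U\phi$ with $U$ bounded. Since $f'(\psi_\pm)=\kappa g'(\psi_\pm)^2\ge0$, \eqref{strauss} shows that the negative part of $U$ is as small as we like on $|r|\ge R$, for a large $R$ depending only on $\cS$. Multiplying by $\phi$ and using \eqref{hardy} gives $\|(\phi,0)\|_{\h(r\ge R)}^2\lesssim|\phi(R)\phi'(R)|$. The ODE on $[R,R+1]$ gives $|\phi'(R)|\lesssim\|(\phi,0)\|_{\h(r\ge R)}$. Hence both quantities are $O(|\phi(R)|)$. Solving the ODE on $[-R,R]$ and repeating the first estimate on the left end, we get $\|(\phi,0)\|_\h\simeq|\phi(R)|$.

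Thus $Q\mapsto Q(R)$ maps the complete space $\cS$ bi-Lipschitzly onto a bounded subset of $\R$. So $\cS$ is compact and its connected subsets are intervals. The energy is constant on them, because the energies of two critical points differ by $O(\|(\phi,0)\|_\h^2)$.

Let $g$ be analytic. Since $\dot H^1(a^{d-1}dr)\subset L^\infty$, the energy is an analytic functional. Its Hessian at $Q\in\cS$ is coercive plus compact. The kernel has dimension at most one: the Wronskian $a^{d-1}(\phi_1\phi_2'-\phi_2\phi_1')$ of two kernel elements is constant and integrable against $dr/a$, hence zero. By Lyapunov--Schmidt reduction, $Q$ is either an isolated critical point or an interior point of an arc of critical points. Such an arc has constant energy, so it lies in $\cS$. Neither alternative can hold at an endpoint of a nontrivial component of $\cS$, so the components are points.

Finally let $g=\sin$ and let $a$ be convex. We may assume $\psi_-=0$ and $\psi_+=n\pi\ge0$. In the variable $x=\int dr/a$ the equation is $Q_{xx}+bQ_x=f(Q)$, where $b=(d-2)a'(r)$ is nondecreasing and changes sign. The function $H=Q_x^2-\kappa\sin^2Q$ vanishes at $\pm\infty$ and satisfies $H_x=-2bQ_x^2$. So $H>0$ unless $Q$ is constant. This settles $n=0$, and shows that $Q_x>0$ if $n\ge1$.

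For $n\ge1$ we use the sliding method \cite{BN}. Let $Q_1,Q_2\in\cS$. Choose $L$ so that $Q_2\le\pi/8$ for $x\le-L$ and $Q_1\ge n\pi-\pi/8$ for $x\ge L$. For $s\ge0$ the function $\phi_s=Q_1(\cdot+s)-Q_2$ satisfies
\[
\phi_s''+b\phi_s'-\big(f(Q_1(\cdot+s))-f(Q_2)\big)=\big(b-b(\cdot+s)\big)Q_1'(\cdot+s)\le0 .
\]
As $f'>0$ within $\pi/8$ of $\pi\Z$, $\phi_s$ has no negative minimum in $|x|>L$. Hence $\phi_s\ge0$ on $[-L,L]$ implies $\phi_s\ge0$ on $\R$, and this is the case for large $s$. If $s>0$ and $\phi_s\ge0$, then $\phi_s>0$ by the strong maximum principle, since $b\not\equiv b(\cdot+s)$; so $s$ can be decreased. Therefore $Q_1\ge Q_2$, and $Q_1=Q_2$ by symmetry.
\end{proof}

\section{Reduction to the Line and the Radiation}

Let $\psi$ be a finite energy solution as in Theorem \ref{t1} or \ref{t2}. By \eqref{strauss}, \eqref{eq} is a one dimensional wave equation with an effectively Lipschitz nonlinearity. Global well-posedness, the conservation laws and the local energy inequality
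\begin{equation}\label{fsp}
\E(\vec\psi(t);[r_1+|t|,r_2-|t|])\le\E(\vec\psi(0);[r_1,r_2])
\end{equation}
are then standard, and multiplier identities are justified by approximation.

We work on the right end; the left end is handled by reflection. The function $u=a^{(d-1)/2}(\psi-\psi_+)$ solves
\begin{equation}\label{equ}
u_{rr}-u_{tt}=Z:=Vu+a^{(d-5)/2}f(\psi),\qquad
V=\frac{(a^{(d-1)/2})''}{a^{(d-1)/2}}=\frac{(d-1)(d-3)+o(1)}{4r^2}.
\end{equation}
For $r\ge0$ we have $|u|\lesssim a^{1/2}$ and $|Z|\lesssim a^{-2}|u|\lesssim a^{-3/2}$. So $Z$ is integrable along characteristics, and there is a function $G_+$ such that, for $t\ge0$ and almost every $r$,
\begin{align}
(u_t-u_r)(t,r)&=2G_+(t-r)+\int_r^\infty Z(t+s-r,s)\,ds,\label{out}\\
(u_t+u_r)(t,r)&=(u_t+u_r)(0,t+r)-\int_r^{t+r}Z(t+r-s,s)\,ds.\label{in}
\end{align}
Letting $t\to\infty$ in \eqref{out} with $t-r$ bounded shows that $\|G_+\|_{L^2(\R)}^2\le\E$. The function $G_+$ is the radiation field of Friedlander \cite{F}. We denote by $G_-$ its analogue on the left end.

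The next result includes the absence of energy in the self-similar region; compare \cite{CKLS} on $\R^{1+2}$.

\begin{ppn}\label{rad}
There are a finite energy solution $\vphi_L$ of \eqref{lin} and a number $E_*$ such that, for every $\e>0$, as $t\to\infty$,
\begin{gather*}
\|\vec\psi(t)-(\psi_\pm,0)-\vec\vphi_L(t)\|_{\h(\pm r\ge\e t)}+\sup_{\pm r\ge\e t}a^{d/2-1}|\psi(t)-\psi_\pm|\to0,\\
\|\vec\vphi_L(t)\|_{\h(|r|\le t/2)}\to0,\qquad \E(\vec\psi(t);|r|\le t/2)\to E_* .
\end{gather*}
\end{ppn}

\begin{proof}
For $\sigma\ge0$ let
\[
\omega(\sigma)=\limsup_{r\to\infty}\ \sup_{0\le t\le(1+\sigma)r}r^{-1/2}|u(t,r)|,
\]
a bounded nondecreasing function. By \eqref{fsp}, together with \eqref{hardy} or \eqref{bog}, we have $|u|\le o_R(1)r^{1/2}$ for $r\ge t+R$. Also $|u(t,r)-u(t,r+R)|\lesssim R^{1/2}$ for $r\ge R$. Hence $\omega(0)=0$.

For $r<t\le(1+\sigma)r$, integrate \eqref{out} along the incoming characteristic from $(\bar r,\bar r)$ to $(t,r)$, where $\bar r=(t+r)/2$. This gives
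\[
|u(t,r)|\le|u(\bar r,\bar r)|+\int_0^{\sigma r}|G_+|+C\sigma r\int_r^\infty s^{-2}\sup_{0\le t'\le s+\sigma r}|u(t',s)|\,ds .
\]
The first two terms are $o(r^{1/2})$. By Fatou's lemma,
\[
\omega(\sigma)\le C\sigma\int_1^\infty s^{-3/2}\omega(\sigma/s)\,ds=C\sigma^{1/2}\int_0^\sigma\omega(\sigma')\sigma'^{-1/2}d\sigma',
\]
and Gronwall's inequality yields $\omega\equiv0$.

Consequently $u/r$ and the integrals in \eqref{out} and \eqref{in} are $o(t^{-1/2})$, uniformly on $\e t\le r\le2t$. The energy in $r\ge2t$ tends to zero by \eqref{fsp}. Therefore
\begin{equation}\label{prof}
a^{(d-1)/2}\big(\psi_t,\psi_r,(\psi-\psi_+)/a\big)-\big(G_+(t-r),-G_+(t-r),0\big)\to0\quad\text{in }L^2(r\ge\e t),
\end{equation}
and similarly on the left. Conservation of energy gives the last claim, with $E_*=\E-\|G_+\|^2_{L^2}-\|G_-\|^2_{L^2}$.

It remains to find $\vphi_L$ with
\[
a^{(d-1)/2}(\p_t\vphi_L,\p_r\vphi_L,\vphi_L/a)-\sum_\pm\big(G_\pm(t\mp r),\mp G_\pm(t\mp r),0\big)\to0\quad\text{in }L^2(\R).
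\]
If $G_\pm=F_\pm'$ with $F_\pm\in C_0^\infty$, then $a^{-(d-1)/2}\sum_\pm F_\pm(t\mp r)$ solves \eqref{lin} up to an error $O(t^{-2})$ in $L^2(a^{d-1}dr)$. Duhamel's formula from $t=\infty$ then produces $\vphi_L$. Its conserved energy is $\|G_+\|_{L^2}^2+\|G_-\|_{L^2}^2$ and is comparable to $\|\vec\vphi_L\|_\h^2$. Such $G_\pm$ are dense in $L^2$, so the general case follows.
\end{proof}

\section{Compactness}

When $d=2$, rescaling produces solutions of \eqref{eq} with $a(r)=r$ on $r>0$. We call this background \emph{the plane}, and impose no condition at $r=0$.

\begin{defn}\label{nr}
A solution of \eqref{eq} on the wormhole or on the plane is \emph{nonradiative} if it is smooth, bounded and defined for all $t\in\R$, its energy is bounded in $t$, and
\begin{equation}\label{sym}
|\p_t^j\psi|+a|\p_t^j\psi_r|\le C_j\,a^{1-d/2-j}\qquad\text{for all }j\ge1 .
\end{equation}
\end{defn}

The end values of such a solution at $r=\pm\infty$ do not depend on $t$, by \eqref{sym}.

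\begin{ppn}\label{comp}
Let $\psi$ be as in Section 3 and let $t_n\to\infty$.
\begin{enumerate}
\item A subsequence of $\psi(t_n+t,r)$ converges locally uniformly to a nonradiative solution on the wormhole.
\item If $d=2$, $r_n\to\infty$ and $r_n/t_n\to0$, a subsequence of $\psi(t_n+r_nt,r_nr)$ converges locally uniformly to a nonradiative solution on the plane.
\end{enumerate}
In both cases the first derivatives converge in $L^2_{loc}(dr)$ for each $t$.
\end{ppn}

\begin{proof}
(1) The energy bound and the Arzel\`a--Ascoli theorem give a locally uniform limit $\psi^*$ of bounded energy. Define $u^*$ and $Z^*$ from $\psi^*$ by the formulas of Section 3. In \eqref{out} and \eqref{in} at time $t_n+t$, the first terms on the right tend to zero in $L^2_{loc}$, being translates of functions that are square integrable near $+\infty$. The integrals converge locally uniformly by dominated convergence. So the derivatives converge in $L^2_{loc}$, and
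\[
(u^*_t\mp u^*_r)(t,r)=\pm\int_r^\infty Z^*(t\pm(s-r),s)\,ds .
\]
Let $r\ge0$. If $\p_t^jZ^*$ is continuous and $O(a^{-3/2-j})$, this formula shows that $\p_t^{j+1}u^*$ and $\p_t^ju^*_r$ are continuous and $O(a^{-1/2-j})$. Since $a^{1-d/2}\lesssim1$, the chain rule then gives $|\p_t^{j+1}Z^*|\lesssim a^{-5/2-j}$. Induction on $j$ proves \eqref{sym} for $r\ge0$. The left end gives it for $r\le0$, and smoothness in $r$ follows from the equation.

(2) Apply the same argument to $r_n^{-1/2}u(t_n+r_nt,r_nr)$ on $r>0$. The rescaled sources are $O(r^{-3/2})$, and by \eqref{conic} and \eqref{euc} they converge to the source for the plane. The function $r_n^{1/2}G_+(t_n+r_n\,\cdot)$ tends to zero in $L^2_{loc}$ because $t_n/r_n\to\infty$, and so does the rescaled data term in \eqref{in}.
\end{proof}

\section{Rigidity Theorem}

\begin{thm}\label{rig}
Under the hypotheses of Theorem \ref{t1} or Theorem \ref{t2}, every nonradiative solution on the wormhole is static. For $d=2$ the same is true on the plane.
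\end{thm}

In this section $\psi$ is a nonradiative solution, and $u$ and $Z$ are as in \eqref{equ}.

\subsection{Evolution in the radial variable}

Let $I(r)$ be either $\R$ or $\{t:|t-t_0|\le\tau_0+r\}$, and put
\[
M_j(r)=\sup_{t\in I(r)}|\p_t^ju(t,r)| .
\]

\begin{lem}\label{side}
For $j\ge1$,
\begin{equation}\label{volt}
M_j(r)\le\int_r^\infty(s-r)\sup_{t\in I(s)}|\p_t^jZ(t,s)|\,ds .
\end{equation}
If $M_1(r)=0$ for all large $r$, then $M_1(r)=0$ whenever $I(r)\neq\varnothing$.
\end{lem}

\begin{proof}
Apply d'Alembert's formula to $v=\p_t^ju$ with the roles of $t$ and $r$ exchanged and with data on $r=R$. By \eqref{sym} the data contribute $O(R^{1/2-j})$. Letting $R\to\infty$,
\[
v(t,r)=\frac12\int_r^\infty\int_{|t'-t|\le s-r}\p_t^jZ(t',s)\,dt'\,ds ,
\]
which gives \eqref{volt}. The last claim follows from $|Z_t|\lesssim a^{-2}|u_t|$ and Gronwall's inequality.
\end{proof}

We will use \eqref{volt} together with the identity
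\begin{equation}\label{gam}
\int_r^\infty(s-r)s^{-2-\gamma}ds=\frac{r^{-\gamma}}{\gamma(\gamma+1)},\qquad\gamma>0 .
\end{equation}
We also need the Landau--Kolmogorov inequality for sup norms on an interval of length $\tau\le\infty$:
\begin{equation}\label{LK}
\|y^{(i)}\|\le C_j\|y\|^{1-i/j}\big(\|y^{(j)}\|+\tau^{-j}\|y\|\big)^{i/j},\qquad0\le i\le j .
\end{equation}
Suppose that $y$ takes values in a fixed bounded set and has oscillation at most $\delta\le1$ on such an interval. Apply \eqref{LK} to $y$ minus a constant in each term of the chain rule. This gives
\begin{equation}\label{moser}
\|\p_t^jf(y)-f'(y)y^{(j)}\|\le C_j\delta\big(\|y^{(j)}\|+\delta\tau^{-j}\big).
\end{equation}
If $d=2$ and $\|y\|\le\delta$, the same argument gives
\begin{equation}\label{moser3}
\|\p_t^j(f(y)-k^2y)\|\le C_j\delta^2\big(\|y^{(j)}\|+\delta\tau^{-j}\big),
\end{equation}
and for $j=1$ the term $\delta\tau^{-j}$ is absent.

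\subsection{Proof of Theorem \ref{rig} for $d\ge3$}

Take $I(r)=\R$. By \eqref{strauss}, the oscillation of $\psi(\cdot,r)$ on $\R$ tends to zero as $r\to\infty$. By \eqref{moser} with $\tau=\infty$, there is a constant $K$ \emph{independent of $j$} such that $|\p_t^jZ|\le Kr^{-2}M_j(r)$ for $r\ge R_j$. Choose $j$ so that $\gamma=j-\frac12$ satisfies $\gamma(\gamma+1)\ge2K$. The quantity $Y=\sup_{r\ge R_j}r^\gamma M_j(r)$ is finite by \eqref{sym}, and $Y\le Y/2$ by \eqref{volt} and \eqref{gam}. So for $r\ge R_j$ the function $\psi(\cdot,r)$ is a bounded polynomial, hence constant. By Lemma \ref{side}, $\psi_t\equiv0$. \qed

\subsection{Proof of Theorem \ref{rig} for $d=2$}

By \eqref{euc} we may choose the origins of $x$ and $r$ so that $x=0$ at $r=0$ and
\begin{equation}\label{Lam}
a^2=\Lambda e^{2|x|}+O(1)
\end{equation}
for one constant $\Lambda>0$. On the plane, $a^2=\Lambda e^{2x}$ with $\Lambda=1$. In both cases $r\simeq a\simeq e^x$ for $x\ge1$. Primes on functions of $x$ denote $x$--derivatives. We assume that $\psi$ is not static, normalize $\psi_+=0$, and derive a contradiction in three steps.

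\subsubsection{Step 1: The far field}

\begin{lem}\label{far}
There are an integer $m$ with $1\le m\le k-1$ and a number $c\ne0$ with the following property. Let $\e>0$, let $T$ be large, and put $W=(T+r)^mr^{-k}$. For $r\ge T^{m/k+\e}$ and $|t|\le2T+r$,
\begin{gather}
|\psi|+(T+r)^2|\psi_{tt}|\lesssim W,\label{far1}\\
|\psi-ct^me^{-kx}|\lesssim W\big(r^{-2+\e}+T^{-1}+r^2T^{-2}+W^2\big).\label{far2}
\end{gather}
\end{lem}

For $k=1$ there is no such $m$, so the lemma is already a contradiction.

\begin{proof}
For $T\ge0$ let $I(r)=[-T-r,T+r]$, $A(r)=\sup_{I(r)}|\psi|$ and $B_j(r)=\sup_{I(r)}|\p_t^j\psi|$. We have
\[
Z=(k^2-\tfrac14+o(1))r^{-2}u+a^{-3/2}(f(\psi)-k^2\psi).
\]
Use \eqref{volt}, \eqref{moser3} and \eqref{gam} with $\gamma=k$. Since $k(k+1)>k^2-\frac14$, the terms linear in $M_j$ can be absorbed. We obtain $\delta$ and $R_0$, independent of $T$, such that for $1\le j\le k+2$ and $r\ge R_0$,
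\begin{equation}\label{B}
B_j(r)\lesssim\sup_{s\ge r}\,(s/r)^{k+1/2}(T+s)^{-j}A(s)^3,
\end{equation}
uniformly in $T$, provided that $A\le\delta$ on $[r,\infty)$ and that $s^{k+1/2}B_j(s)$ is bounded as $s\to\infty$. For $j=1$ the conclusion is $B_1(r)=0$. For $j>k$ the boundedness condition follows from \eqref{sym}.

\emph{(a) Some decay.} Fix $T$ and let $r$ be large; in (a) and (b) constants may depend on $T$. By \eqref{fsp} and \eqref{bog}, $\psi$ is small on $r\ge R+|t|$ when $R$ is large. As $|\psi_t|\lesssim r^{-1}$, it follows that $A(r)\to0$. Put $\tilde A(r)=\sup_{s\ge r}(r/s)^{1/6}A(s)$. Then \eqref{B} gives $r^jB_j\lesssim\tilde A^3$ for $j=k+1,k+2$, and \eqref{LK} gives $r^jB_j\lesssim\tilde A$ for $j\le k$.

Let $b_j(x)=\p_t^j\psi(0,x)$ and $Y_j=r^j|b_j|$. By Taylor's formula in $t$,
\begin{equation}\label{tay}
A\lesssim\sum_{j\le k}Y_j+\tilde A^3,\qquad A\lesssim\sup_{|t|\le r/2}|\psi|+\tilde A^3 .
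\end{equation}
By \eqref{fsp}, $\sup_{|t|\le r/2}\psi^2\lesssim\E(\vec\psi(0);[r/2,3r])$. So the second bound in \eqref{tay} gives $\tilde A(r)^2\lesssim\sup_{s\ge r}(r/s)^{1/3}\E(\vec\psi(0);[s/2,3s])$, and therefore $\int^\infty\tilde A^2dx<\infty$. Differentiating \eqref{eqx} in $t$ and using \eqref{moser3}, we find
\begin{equation}\label{ode}
|b_j''-k^2b_j|\lesssim r^{-j}\big(Y_{j+2}+\tilde A^3\big),\qquad0\le j\le k .
\end{equation}

For large $x_0$ let $A^*(x_0)=\sup_{x\ge x_0}A$ and $\delta_0=A^*(x_0)^2+\int_{x_0}^\infty\tilde A^2dx$, so that $\delta_0\to0$ as $x_0\to\infty$. Since $b_k=o(e^{-kx})$, we may integrate \eqref{ode} from infinity, and obtain $Y_k\lesssim\int_x^\infty\tilde A^3\le\delta_0A^*(x_0)$ for $x\ge x_0$. For $j<k$, the Green function of $\p_x^2-k^2$ on $[x_0,\infty)$ gives
\[
Y_j(x)\lesssim e^{-(x-x_0)}A^*(x_0)+\int_{x_0}^\infty e^{-|x-x'|}\big(Y_{j+2}+\tilde A^3\big)dx' .
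\]
By downward induction on $j$ and \eqref{tay}, $A(x)\lesssim(e^{-(x-x_0)/2}+\delta_0)A^*(x_0)$. Hence $A^*(x_0+L)\le\frac12A^*(x_0)$ for a fixed $L$ and all large $x_0$. It follows that $A\lesssim r^{-\sigma}$ for some $\sigma>0$.

\emph{(b) The leading coefficient.} Take $T=0$. A bounded solution of $b''-k^2b=O(e^{-\rho x})$, with $0<\rho\ne k$, is a multiple of $e^{-kx}$ plus $O(e^{-\rho x})$. Suppose that $A\lesssim r^{-\sigma}$, and let $\sigma'\in(2\sigma,3\sigma)$ be a noninteger. There are two cases.

If $Y_j\lesssim r^{-\sigma'}$ for all $j\le k$, then $A\lesssim r^{-\sigma'}$, and we repeat the argument with $\sigma'$ in place of $\sigma$. If this goes on forever, $A$ decays faster than every power, and we put $m=c=0$.

Otherwise, let $m\le k$ be the largest index for which $Y_m\lesssim r^{-\sigma'}$ fails. By \eqref{ode}, $b_m=m!\,ce^{-kx}+O(r^{-m-\sigma'})$ with $c\neq0$ and $k-m<\sigma'$. We have $m<k$ because $Y_k\to0$. Downward induction in \eqref{ode} gives $Y_j\lesssim r^{m-k}$ for $j\le m$, so $A\lesssim r^{m-k}$. Now repeat the argument with $\sigma=k-m\ge1$ and a noninteger $\sigma'<3\sigma$ close to $3\sigma$. The largest failing index is again $m$, since a larger one would violate $Y_j\lesssim\tilde A$.

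In both cases we arrive at
\begin{equation}\label{bj}
Y_j\lesssim r^{m-k}\quad(j\le m),\qquad Y_j\lesssim r^{m-k-2+\e}\quad(m<j\le k+2),\qquad b_m=m!\,ce^{-kx}+O(r^{-k-2+\e}).
\end{equation}
If $m\ge1$, one more application of \eqref{ode} gives $b_{m-1}=O(r^{-k})$.

For any fixed $T$, \eqref{tay} now gives $\tilde A\lesssim r^{m-k}$. Expanding $\p_t^{m+1}\psi$ about $t=0$, with remainder controlled by $B_{k+1}$, we get $B_{m+1}\lesssim r^{-k-2}$. Thus \eqref{B} applies with $j=m+1$. If $m=0$, it gives $B_1=0$ for large $r$. Since $T$ is arbitrary, Lemma \ref{side} would then make $\psi$ static. So $m\ge1$ and $c\ne0$.

\emph{(c) Uniformity in $T$.} By \eqref{bj}, the Taylor polynomial $P=\sum_{j\le m}b_jt^j/j!$ satisfies $|P|\le K_0W$ on $I(r)$, with $K_0$ independent of $T$. Moreover $|\psi-P|\le(T+r)^{m+1}B_{m+1}$, which is $o(W)$ as $r\to\infty$. Suppose that $A\le2K_0W$ on $[r,\infty)$, where $r\ge\frac12T^{m/k+\e}$, so that $W$ is small. For $j=m+1$ and $j=k+1$ the function $s^{k+1/2}(T+s)^{-j}W(s)^3$ is decreasing. Hence \eqref{B} gives
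\[
|\psi-P|+(T+r)^{k+1}B_{k+1}\lesssim W^3\quad\text{on }I(r).
\]
This improves the assumption, which therefore holds for all such $r$ by continuity. Now \eqref{far1} follows from \eqref{LK}, and \eqref{far2} follows from \eqref{bj} and the bound on $b_{m-1}$. Finally, replace $T$ by $2T$.
\end{proof}

\subsubsection{Step 2: A chain of kinks}

From now on $k\ge2$. Replacing $\psi$ by $-\psi$ if necessary, we assume $c>0$. Put $\al=m/k\in(0,1)$ and $\mu=2\Lambda\int e^{2x}Q'(x)^2dx<\infty$. For any positive function $\lam(t)$, direct computation gives
\begin{equation}\label{force}
-2\Lambda\int e^{2x}\,\p_t^2[Q(x-\log\lam)]\,Q'(x-\log\lam)\,dx=\mu\lam\ddot\lam .
\end{equation}
For large $t$ define
\[
\lam_1=(ct^m/2)^{1/k},\qquad H_1=\mu\lam_1\ddot\lam_1<0,\qquad D=\frac1k\log\frac{16k^2}{|H_1|},\qquad X_i=\log\lam_1-(i-1)D,
\]
and $\Psi=\sum_{i\ge1}(-1)^{i-1}Q(x-X_i(t))$. The functions $D$ and $X_i$ are affine in $\log t$.

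We study $\psi$ at times $t\simeq T\to\infty$, using the notation
\[
h=T^{2\al-2},\qquad z=x-\al\log T,\qquad S=e^{-k|z|},\qquad
\theta=T^{-1}+T^{-2\al}+h^{\frac k{k+1}}+h^{\frac9{20}(1+\frac2k)} .
\]
Then $|H_1|\simeq e^{-kD}\simeq h\le\theta$ and $X_1=\al\log T+O(1)$. We write $F\lx F'$, or $F=O^*(F')$, if $|F|\le C_\e T^\e F'$ for every $\e>0$ and all $T\ge T_\e$. The letter $\eta$ denotes a positive constant that may decrease from line to line.

For a solution of $y''=f(y)+w$ we put
\[
H=y'^2-k^2\sin^2y,\qquad\text{so that}\qquad H'=2wy' .
\]
A \emph{crossing} is a point where $y=\pi/2$, and a \emph{turning point} is a point where $y'=0$.

\begin{lem}\label{gap}
Suppose that $y''=f(y)+w$ on an interval $J$, and that on $J$
\begin{equation}\label{hyp}
0<y<\pi,\qquad\sin y\gtrsim h^{1/2},\qquad|y'|\lesssim\sin y,\qquad|H|+|w|\lx h,\qquad\Gamma:=\int_J\frac{|w|}{\sin y}\,dx\lx\theta .
\end{equation}
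Then crossings and turning points alternate, and there are infinitely many of them if $J$ is unbounded. If a crossing $x'$ and a turning point $\bar x$ are adjacent, then
\begin{equation}\label{len}
2k|x'-\bar x|=\log\frac{16k^2}{|H(\bar x)|}+O^*(\theta),
\end{equation}
and between them $y=Q(\pm(x-x'))+O^*(h^{1/2})$ in $C^1$.
\end{lem}

\begin{proof}
Write $\cos y=\varkappa\sin\phi$ and $y'=-k\varkappa\cos\phi$, where $\varkappa^2=1+H/k^2$. Then
\[
\phi'=k\sin y+\frac{w\cos y}{k\varkappa^2}\gtrsim h^{1/2},\qquad\sin^2y=\cos^2\phi-\frac H{k^2}\sin^2\phi .
\]
Crossings correspond to $\phi\in\pi\Z$ and turning points to $\phi\in\frac\pi2+\pi\Z$, which proves the first claim. At a turning point, $-H(\bar x)=k^2\sin^2y(\bar x)\gtrsim h$.

Since $\sin y$ increases from $\bar x$ to $x'$, we have between these points
\[
|H(x)-H(\bar x)|\lesssim\Big|\int_{\bar x}^x|w|\sin y\Big|\le\Gamma\sin^2y(x).
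\]
So $\varsigma=(\cos^2\phi+k^{-2}|H(\bar x)|\sin^2\phi)^{1/2}$ equals $(1+O(\Gamma))\sin y$, and $\phi'/\varsigma=k+O(\Gamma+|w|/\sin y)$. Integrating, and using
\[
\int_0^{\pi/2}(\cos^2\phi+\delta\sin^2\phi)^{-1/2}d\phi=\frac12\log\frac{16}\delta+O(\delta|\log\delta|),
\]
we obtain \eqref{len}.

Finally, $y'=\mp k\sin y+O^*(h^{1/2})$ between $x'$ and $\bar x$. The kink solves this equation without the error term. Followed away from $x'$, the equation is nonexpanding on the relevant side of $\pi/2$. Since $|x'-\bar x|\lesssim\log T$, the last claim follows.
\end{proof}

Let $I(r)=\{t:|t-T|\le T/4+r\}$, and let $x^\sharp$ be the point where $r=T/4$. Put $x_{\min}=0$ on the wormhole. On the plane put $x_{\min}=-C_0\log T$, with $C_0$ an arbitrary fixed constant. For $x_{\min}\le x\le x^\sharp$ and $t\in I(r)$ we have $|\p_t^j\Psi|\lesssim_jT^{-j}$.

\begin{lem}\label{chain}
If $T$ is large, then $|\psi-\Psi|\le T^{-\eta}$ for $x_{\min}\le x\le x^\sharp$ and $t\in I(r)$.
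\end{lem}

\begin{proof}
Define $x_*<x_o$, and the corresponding values $z_*<0<z_o$, by
\[
e^{kz_*}=h^{9/20},\qquad e^{-2(k+1)z_o}=h .
\]
For $x\ge x_o$ the claim follows from \eqref{far1}. By continuity, it suffices to prove the claim on $[x_0,x^\sharp]$, for $x_{\min}\le x_0\le x_o$, under the assumption
\begin{equation}\label{boot}
|\psi-\Psi|\le1/\log T\qquad\text{for }x_0\le x\le x^\sharp,\quad t\in I(r).
\end{equation}
All estimates below are uniform in $x_0$.

\emph{(a) Slow variation in time.} Let $\varrho=1+r$ on the wormhole and $\varrho=r$ on the plane. Fix $j$. By \eqref{boot}, if $\delta_j$ is small and $T$ is large, then $\psi(\cdot,r)$ has small oscillation on subintervals of $I(r)$ of length $\delta_jT$. So \eqref{moser} gives
\[
|\p_t^jZ|\le K\varrho^{-2}M_j+C_j\varrho^{-3/2}T^{-j}\qquad\text{for }x_0\le x\le x^\sharp,\quad t\in I(r),
\]
with $K$ independent of $j$. For $x\ge x^\sharp$ we use $|\p_t^jZ|\lesssim_jr^{-3/2-j}$. Fix $\gamma$ with $\gamma(\gamma+1)\ge2K$. Then \eqref{volt} and \eqref{gam} give $\varrho^\gamma M_j\lesssim_jT^{\gamma+1/2-j}$ on $[x_0,x^\sharp]$. Thus $|\p_t^j\psi|\lesssim_jT^{C_1-j}$, with $C_1$ independent of $j$.

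Taking $j$ large in \eqref{LK}, we conclude the following for each $x\in[x_0,x^\sharp]$. If $|\p_t^j\Phi|\lesssim_jT^{-j}$ for all $j$, and $T^{-C}\le\omega\lesssim1$, then
\begin{equation}\label{interp}
\sup_{I(r)}|\psi-\Phi|\lx\omega\quad\Longrightarrow\quad\sup_{I(r)}|\p_t^2(\psi-\Phi)|\lx T^{-2}\omega .
\end{equation}

Now fix $t\in I(r(x_0))$. Let $w=a^2\psi_{tt}(t,\cdot)$ for $x\ge x_0$, and $w=0$ for $x<x_0$. Let $y$ be the solution of $y''=f(y)+w$ on $\R$ that equals $\psi(t,\cdot)$ for $x\ge x_0$. By \eqref{interp} with $\Phi=0$ and by \eqref{far1},
\begin{equation}\label{w}
|w|\lx he^{2z}\min(1,e^{-kz})\quad(x\le x^\sharp),\qquad|w|+|y|+|y'|\lesssim r^{m-k}\quad(x\ge x^\sharp).
\end{equation}
Note that $e^{z}\simeq h^{-1/2}$ and $r^{m-k}\simeq h^{k/2}$ at $x^\sharp$.

\emph{(b) The first kink.} Let $Q_1=Q(x-X_1(t))$. We claim that
\begin{equation}\label{first}
|y-Q_1|+|y'-Q_1'|\lx S\big(\theta+he^{2z}+he^{-2kz}\big)\qquad\text{for }x_*\le x\le x^\sharp .
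\end{equation}
For $x\ge x_o$ the bound on $y-Q_1$ follows from \eqref{far2}, because $W\simeq S$ and $S^2\le\theta$ there.

To the left of $x_o$ write $y=Q(x-\xi(x))$. At $x_o$ we have $he^{2z_o}=h^{k/(k+1)}$, so $\xi(x_o)=X_1+O^*(\theta)$. The function $p=y'+k\sin y$ satisfies
\[
p'=k(\cos y)\,p+w,\qquad p=k(\sin y)\,\xi' ,
\]
the second equation holding where $\xi$ is defined. As long as $|\xi-X_1|\le1$ on $[x,x_o]$, we have $\sin y\simeq S$ there, and $\int_x^\infty|\cos y-\operatorname{sgn}z|\lesssim1$. Integrating the equation for $p$ from infinity and using \eqref{w}, we get
\[
|p(x)|\lesssim S(x)^{-1}\int_x^\infty S|w|\lx S\big(he^{2z}+he^{-2kz}\big).
\]
This also holds on $[x_o,x^\sharp]$. Hence $|\xi-X_1|\lx\theta+he^{-2kz}$, and the right side is at most $\theta+h^{1/10}$ for $x\ge x_*$. So $|\xi-X_1|\le1$ persists down to $x_*$. Since $y'-Q_1'=p-k(\sin y-\sin Q_1)$, \eqref{first} follows.

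In particular $y$ has a crossing $x_1=X_1+O^*(\theta)$, and $|H|=|p(p-2k\sin y)|\lx h$ on $[x_*,x_1]$. Also $|\Psi-Q_1|\lesssim he^{-kz}$ for $x\ge x_*$. So \eqref{first} proves the claim of the lemma on $[\max(x_0,x_*),x^\sharp]$.

\emph{(c) The value of $H$.} Given $x\in[\max(x_0,x_*),x^\sharp]$, the bound \eqref{first} for $\psi-Q_1$ holds at all times in $I(r(x))$. Indeed, we may use \eqref{far2} if $x\ge x_o$, and (b) with $x_0$ replaced by $x$ otherwise. By \eqref{interp}, the same bound holds for $T^2\p_t^2(\psi-Q_1)$.

Let $x\ge\max(x_0,x_*)$ and $z\le0$. We compute $H(x)=-2\int_x^\infty wy'$ by comparison with \eqref{force}. The region beyond $x^\sharp$ contributes $O(h^k)$ to both integrals. Replacing $\psi$ by $Q_1$ on $[x,x^\sharp]$ costs
\[
O^*\Big(\int_x^{x^\sharp}he^{2z}S^2\big(\theta+he^{2z}+he^{-2kz}\big)\Big)=O^*(h\theta),
\]
where we used $k\ge2$. Replacing $a^2$ by $\Lambda e^{2x}$ costs $O(T^{-2})=O(hT^{-2\al})$. The part of \eqref{force} to the left of $x$ is $O(he^{(2k+2)z})$. Therefore
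\begin{equation}\label{H}
H(x)=H_1+O^*\big(h\theta+he^{(2k+2)z}\big).
\end{equation}

\emph{(d) The other kinks.} Suppose that $x_0\le x_*$. Then $H(x_*)=H_1+O^*(h\theta)$. As long as $|H|\le1$ we have $|y'|\lesssim1$. So \eqref{w} gives
\begin{equation}\label{H2}
H(x)=H_1+O^*(h\theta+he^{2z_*})=H_1(1+O(T^{-\eta}))<0\qquad\text{for all }x\le x_* .
\end{equation}
For these $x$ it follows that $\sin y\gtrsim h^{1/2}$ and $|y'|\le k\sin y$. On $[x_*,x_1]$ we have $|y'|\simeq\sin y\simeq S$. Moreover
\[
\int_{-\infty}^{x_1}\frac{|w|}{\sin y}\lx he^{(2-k)z_*}+h^{1/2}e^{2z_*}\lesssim\theta .
\]
Thus \eqref{hyp} holds on $(-\infty,x_1]$. Let $x_1>\bar x_1>x_2>\bar x_2>\cdots$ be the crossings and turning points. By \eqref{len} and \eqref{H2}, for each fixed $i$,
\[
x_i=X_i+O(T^{-\eta}),\qquad\bar x_i=X_i-D/2+O(T^{-\eta}).
\]
Only boundedly many of these points lie to the right of $x_{\min}$. The last assertion of Lemma \ref{gap} now gives $|y-\Psi|\le T^{-\eta}$ on $[x_0,x_1]$, which completes the proof.

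We record one refinement. On $[\bar x_1,x_*]$ we have $|y'|\lesssim\sin y(x_*)\simeq h^{9/20}$, so
\begin{equation}\label{H3}
H(\bar x_1)=H_1+O^*\big(h\theta+he^{2z_*}h^{9/20}\big)=H_1(1+O^*(\theta)).\qedhere
\end{equation}
\end{proof}

\subsubsection{Step 3: Conclusion of the proof}

On the plane, Lemma \ref{chain} with $C_0$ large shows that $\psi(T,\cdot)$ passes arbitrarily many times between neighborhoods of $0$ and $\pi$. By \eqref{bog}, this contradicts the bound on the energy.

On the wormhole, apply Steps 1 and 2 to both ends, with $x_0=0$ and $t=T$. Let $y=\psi(T,\cdot)$ and $w=a^2\psi_{tt}(T,\cdot)$ on all of $\R$. By \eqref{H} or \eqref{H2}, $H(0)=H_1(1+o(1))$, and the same holds with the $H_1$ of the left end. Both are constant multiples of powers of $T$, so they coincide. Hence $\al$ and $\lam_1$ are the same for the two ends.

The bounds in the proof of Lemma \ref{chain}, used on $x\ge0$ and in reflected form on $x\le0$, show that \eqref{hyp} holds between the two outermost crossings. Denote the crossings and turning points by $x_1>\bar x_1>\dots>\bar x_{N-1}>x_N$. Here $N\ge2$, and $N$ is bounded by \eqref{bog}. We have
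\[
x_1=X_1+O^*(\theta),\qquad x_N=-X_1+O^*(\theta),\qquad H(\bar x_i)=H_1(1+O(T^{-\eta})).
\]
Summing \eqref{len} gives
\begin{equation}\label{sum}
2kX_1=\sum_{i=1}^{N-1}\log\frac{16k^2}{|H(\bar x_i)|}+O^*(\theta)=(N-1)kD+O(T^{-\eta}).
\end{equation}
Since $X_1$ and $D$ are affine in $\log T$, the integer $N$ is constant for large $T$, and
\begin{equation}\label{exact}
2X_1=(N-1)D\qquad\text{exactly}.
\end{equation}
Comparing the coefficients of $\log T$ gives $k\al=(N-1)(1-\al)$. With $n=N-1+k$ this reads
\[
\al=\frac{N-1}n,\qquad(k-m)\,n=k^2 .
\]
So $n$ divides $k^2$. This is impossible for $N=2$. For $N=3$ it forces $k+2$ to divide $4$, so $k=2$. Conversely, $k=2$ forces $m=1$ and $N=3$. Two cases remain.

\emph{Case 1: $k=2$, $m=1$, $N=3$.} Three alternating crossings lead from $\psi_+=0$ to $\psi_-=\pi$. Without the normalization $c>0$, this says that $\psi_-=\pi\operatorname{sgn}c$. But $\psi(-t,r)$ is also nonradiative, has the same end values, and has the coefficient $-c$ because $m$ is odd. This is a contradiction.

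\emph{Case 2: $k\ge3$, $N\ge4$.} We compute the next term in \eqref{sum}. Here $h=T^{-2k/n}$ and $n\ge6$, so each term of $\theta$ is at most $T^{-9/(2n)}$. Put $\lam_2=e^{X_2}$ and $H_2=\mu\lam_2\ddot\lam_2$. The function $\lam_2$ is a multiple of $t^\beta$ with $\beta=(N-3)/n\in(0,1)$. Hence, at $t=T$,
\begin{equation}\label{ratio}
H_2/H_1=C_2T^{-4/n}\quad\text{with }C_2>0,\qquad\text{and}\qquad\theta\lesssim T^{-1/(2n)}H_2/H_1 .
\end{equation}

Let $J_2=[X_2-D/4,\bar x_1]$, which lies in $x>0$ by \eqref{exact}, and let $\Phi=\pi-Q(x-X_2(t))$. On $J_2$, Lemma \ref{chain} and \eqref{interp} give $|\p_t^2(\psi-\Phi)|\le T^{-2-\eta}$. Lemma \ref{gap} gives $|y'-\Phi_x|\le T^{-\eta}$ and $|y'|\lx e^{-k|x-X_2|}$ there. Also $|\Phi_{tt}|\lesssim T^{-2}e^{-k|x-X_2|}$. Since $k\ge3$, we have $\int e^{2x}e^{-k|x-X_2|}dx\lesssim\lam_2^2$. Using \eqref{Lam} and \eqref{force}, we conclude that
\[
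H(X_2-D/4)-H(\bar x_1)=-2\int_{J_2}wy'=-2\int_{J_2}a^2\Phi_{tt}\Phi_x+O(T^{-2-\eta}\lam_2^2)=H_2(1+o(1)).
\]
On the interval $|x|\le X_2-D/4$, the total variation of $H$ is $O^*(T^{-2}\lam_2^2e^{-D/2})=o(|H_2|)$. By \eqref{exact}, this interval contains $\bar x_2,\dots,\bar x_{N-2}$. Together with \eqref{H3}, its analogue on the left, and \eqref{ratio}, this gives
\[
H(\bar x_i)=H_1+o(|H_2|)\quad(i=1,\ N-1),\qquad H(\bar x_i)=H_1+H_2+o(|H_2|)\quad(2\le i\le N-2).
\]
The first equality in \eqref{sum} becomes
\[
2kX_1=(N-1)kD-(N-3+o(1))\,C_2T^{-4/n},
\]
which contradicts \eqref{exact}. Theorem \ref{rig} is proved. \qed

\section{Proofs of Theorem \ref{t1} and Theorem \ref{t2}}

Let $\psi$ be a finite energy solution, and let $\vphi_L$ and $E_*$ be as in Proposition \ref{rad}. We write $\langle\cdot\rangle_T$ for the average over $t\in[T,2T]$. By Proposition \ref{rad}, $\|\vec\psi(t)-(\psi_\pm,0)\|_{\h(\e t\le\pm r\le t/2)}\to0$ for every $\e>0$. For $t\in[T,2T]$ this has two consequences.
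\begin{itemize}
\item Errors from a cutoff in $T/4\le|r|\le T/2$ tend to zero as $T\to\infty$.
\item The virial functionals below are $o(T)$, because they are bounded by the integral over $|r|\le T/2$ of $a$ times a density of bounded mass, and the part of that mass in $|r|\ge\e T$ tends to zero. So their time derivatives have average $o(1)$.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{t1}]
Let $\Omega$ be the set of locally uniform limits of $\psi(t_n)$ as $t_n\to\infty$. It is compact and connected. By Proposition \ref{comp}, Theorem \ref{rig} and \eqref{strauss}, it is contained in the set $\cS$ of Proposition \ref{harm} with $E_0=\E(\vec\psi)$. On $\cS$, locally uniform convergence is equivalent to convergence in $\h$. So all elements of $\Omega$ have the same energy $E_\Omega$, and their tails in $\h(|r|\ge R)$ are uniformly $o_R(1)$. By the convergence of derivatives in Proposition \ref{comp}, we can choose $Q_t\in\Omega$ with
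\begin{equation}\label{loc}
\|\vec\psi(t)-(Q_t,0)\|_{\h(|r|\le R)}\to0\qquad\text{for every }R.
\end{equation}

We claim that $E_*\le E_\Omega$. Uniformly in $t$, as $r\to\infty$,
\[
Z=(\mu_++o(1))\frac u{r^2},\qquad\mu_+=\frac{(d-1)(d-3)}4+\frac{f'(\psi_+)}{a_+^2}\ge0 .
\]
Let $\chi$ be supported in $[R,T/2]$ and equal to $1$ on $[2R,T/4]$, with $|r\chi'|\lesssim1$. The integral $\int_1^\infty(u_t^2+u_r^2+u^2r^{-2})dr$ is bounded by \eqref{hardy}. Hence \eqref{equ} gives
\[
\frac d{dt}\int r\chi^2u_tu_r\,dr=-\frac12\int\chi^2\Big(u_t^2+u_r^2+\mu_+\frac{u^2}{r^2}\Big)dr+o_R(1)+o_T(1),
\]
where \eqref{loc} controls the errors on $[R,2R]$, and $o_T(1)\to0$ as $T\to\infty$ for fixed $R$. Average in $t$, apply Hardy's inequality to $\chi u$, and argue likewise on the left end. This yields
\[
\big\langle\E(\vec\psi(t);2R\le|r|\le t/2)\big\rangle_T\le o_R(1)+o_T(1).
\]
Together with \eqref{loc}, this proves the claim.

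It follows from the claim and \eqref{loc} that
\[
\limsup_{t\to\infty}\E(\vec\psi(t);R\le|r|\le t/2)=o_R(1).
\]
By Hardy's inequality, whose boundary terms at $|r|=t/2$ vanish in the limit by Proposition \ref{rad}, the same holds for the norms of $\vec\psi(t)-(\psi_\pm,0)$ in $\h(R\le\pm r\le t/2)$. Combining this with \eqref{loc} and Proposition \ref{rad} gives the decomposition. The last two assertions follow from Proposition \ref{harm}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
Let $t_n\to\infty$ and let $x_n$ be arbitrary. By Propositions \ref{rad} and \ref{comp} and Theorem \ref{rig}, a subsequence of $\psi(t_n,x_n+\cdot)$ converges locally uniformly to a kink or to a constant in $\pi\Z$. If $e^{|x_n|}/t_n\to0$, then $\psi_x$ also converges in $L^2_{loc}(dx)$, and $a\psi_t\to0$ in $L^2_{loc}(dx)$. If $e^{|x_n|}\gtrsim t_n$, the limit is constant.

The function $\bar\psi(t,x)=\frac12\int_{-1}^1\psi(t,x+x')\,dx'$ is $C^1$. The corresponding average of a kink lies in $\frac\pi2+\pi\Z$ only at the center of the kink, where its derivative is nonzero. Hence, for large $t$, the zeros of $\cos\bar\psi(t,\cdot)$ are simple and lie in $|r|\le t/2$. By the implicit function theorem they form a fixed number of $C^1$ curves $c_1(t)<\dots<c_N(t)$.

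Every limit at $x_n=c_j(t_n)$ is a kink centered at the origin, whose level and orientation are fixed by continuity in $t$. So $c_{j+1}-c_j\to\infty$ and $e^{|c_j|}/t\to0$. If the distance from $x_n$ to the points $c_j(t_n)$ tends to infinity, the limit is constant. It follows that, for suitable signs $\iota_j$,
\begin{equation}\label{loc2}
\vec\psi(t)-\Big(\psi_++\sum_j\iota_jQ(x-c_j(t)),0\Big)\to0\quad\text{in }\h(U_L(t)),\qquad U_L(t)=\bigcup_j\{|x-c_j(t)|\le L\},
\end{equation}
for every $L$, and that the first component tends to zero uniformly on $\R$.

We claim that $E_*\le2kN$. Let $\chi$ be equal to $1$ on $|r|\le T/4$ and supported in $|r|\le T/2$, with $|\chi_x|\lesssim1$. Put $\zeta=\chi\tanh x$. By \eqref{eqx},
\[
\frac d{dt}\int\zeta a^2\psi_t\psi_x\,dx=-\frac12\int(\zeta a^2)_x\psi_t^2\,dx-\frac12\int\zeta_x\big(\psi_x^2-k^2\sin^2\psi\big)dx .
\]
The last integral tends to zero, since $(\tanh x)'$ decays and $\psi_x^2=k^2\sin^2\psi$ for every local limit. We have $(a^2\tanh x)_x\ge a^2$ outside a compact set, and $\psi_t\to0$ in $L^2$ on compact sets. Hence $\langle\int\chi a^2\psi_t^2\,dx\rangle_T\to0$.

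Next, following Jia and Kenig \cite{JK}, we use the identity
\[
\frac d{dt}\int\chi a^2\psi_t\sin2\psi\,dx=2\int\chi a^2\psi_t^2\cos2\psi\,dx-\int\chi\,\mathcal J\,dx-\int\chi_x\psi_x\sin2\psi\,dx,
\]
where $\mathcal J=2\psi_x^2\cos2\psi+\frac{k^2}2\sin^22\psi$. It shows that $\langle\int\chi\mathcal J\,dx\rangle_T\to0$. For a kink, $\mathcal J=(\psi_x\sin2\psi)_x$. So by \eqref{loc2}, $U_L(t)$ contributes $o_L(1)+o_T(1)$ to this average. Outside $U_L(t)$, for large $L$ and $t$, $\sin\psi$ is small, and so $\mathcal J\ge\psi_x^2+k^2\sin^2\psi$. Thus the averaged energy in $\{|r|\le t/2\}\setminus U_L(t)$ is at most $o_L(1)+o_T(1)$, which proves the claim.

By \eqref{loc2}, the energy in $U_L(t)$ tends to $2kN-o_L(1)$ as $t\to\infty$. The claim therefore gives
\[
\limsup_{t\to\infty}\E\big(\vec\psi(t);\{|r|\le t/2\}\setminus U_L(t)\big)=o_L(1),
\]
now without averaging. On each component of this set, $\psi$ is uniformly close to one multiple $j\pi$ of $\pi$, so the energy controls the $\h$ norm of $\vec\psi-(j\pi,0)$ there. The sum of kinks in \eqref{loc2} is within $o_L(1)$ of the same constant in that norm. Together with \eqref{loc2} and Proposition \ref{rad}, this proves the theorem.
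\end{proof}

\end{document}
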